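\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{assum*}{Assumptions}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{Extended states in the trimmed Anderson model at strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators on $\Z^d$, $d\ge3$, with a random
potential carried by a periodic sublattice. For single-site laws with
Cauchy tails, we prove that the spectrum is purely absolutely continuous
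at strong disorder on regular band intervals of the operator restricted to
the non-random sites, as conjectured by Elgart and Sodin. We also show that
absolutely continuous spectrum can be present at every disorder strength
when the non-random sites are isolated points.
\end{abstract}

\section{Introduction}

The $\Gamma$-trimmed Anderson model is the operator
\[ H(g)=-\Delta+V_0+gV \quad\text{on }\ell^2(\Z^d), \]
where $V_0$ is deterministic, and $V$ is independent and identically
distributed on $\Gamma\subset\Z^d$ and vanishes elsewhere. Let $H_\Gamma$
be the restriction of $H(0)$ to $\Gamma^c$. Following results at the bottom
of the spectrum \cite{EK,RM}, Elgart and Sodin \cite{ES} proved that every
energy outside $\sigma(H_\Gamma)$ is localised when $g$ is large.

Two questions about $\sigma(H_\Gamma)$ itself were raised in \cite{ES}. If
$H_\Gamma$ has a band of absolutely continuous spectrum and $d\ge3$, does
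$H(g)$ inherit it? If all components of $\Gamma^c$ are finite, is the
spectrum of $H(g)$ pure point for large $g$? We answer the first question
affirmatively at regular energies, and the second negatively, under the
following

\begin{assum*}\hfill
\begin{enumerate}
\item[{\bf Inv)}] $d\ge3$, and $\Gamma\ne\emptyset$ and $V_0$ are periodic
under a subgroup of finite index.
\item[{\bf Tail)}] The law of $V(x)$, $x\in\Gamma$, has density
$\varrho(v)/(\pi(1+v^2))$, where $\varrho$ is a strictly positive Lipschitz
function on the circle $\R\cup\{\infty\}$.
\end{enumerate}
\end{assum*}

These laws satisfy the regularity assumptions of \cite{ES}. The heavy tails
are needed in our proof, which does not cover bounded or Gaussian
potentials.

\subsection{Delocalisation}

Let $\Sigma$ be the set of quasimomenta $k$ at which $\lambda$ is a Bloch
eigenvalue of $H_\Gamma$. Extend the Bloch wave $\varphi_k$ by zero to
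$\Gamma$, and put $b_k=(H(0)\varphi_k)|_\Gamma$. Call $\lambda$
\emph{regular} if:
\begin{enumerate}
\item on $\Sigma$, the eigenvalue is simple and has non-zero gradient;
\item $\Sigma$ is non-empty and connected, its Gaussian curvature is not
identically zero, and no non-zero translation of the dual torus preserves it;
\item $b_k\neq0$ for each $k\in\Sigma$, and for each $x\in\Gamma$ there is
$k\in\Sigma$ with $b_k(x)\ne0$.
\end{enumerate}
By the last condition, every Bloch wave at energy $\lambda$ is scattered by
the disorder.

\begin{thm}\label{t1}
Let $I$ be a compact interval of regular energies. There is $g_0$ such
that, for each $g\ge g_0$, almost surely $I\subset\sigma(H(g))$ and the
spectrum of $H(g)$ in $I$ is purely absolutely continuous.
\end{thm}

This is the case $d\ge3$ of \cite[Conjecture 1.5]{ES}, for our laws and for
regular energies. Regularity is automatic near the bottom of the spectrum.

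\begin{cor}
Suppose that $\Gamma^c$ is connected and that every site of $\Gamma$ has a
neighbour in $\Gamma^c$. Let $\lambda_0=\inf\sigma(H_\Gamma)$. For some
$\lambda_1>\lambda_0$, the conclusion of Theorem~\ref{t1} holds for all
compact intervals $I\subset(\lambda_0,\lambda_1)$.
\end{cor}

Indeed, by the Perron--Frobenius theorem and the ground state
representation, the lowest band attains its minimum only at $k=0$. There it
is simple and non-degenerate, and $\varphi_0>0$ on $\Gamma^c$. For
$\lambda$ slightly above $\lambda_0$, $\Sigma$ is therefore a small
strictly convex sphere, and $b_k$ vanishes nowhere. Every
$\lambda<\lambda_0$ is localised for large $g$ by \cite[Theorem 1]{ES}, so
the transition takes place at $\lambda_0$ in the limit $g\to\infty$.

\subsection{Failure of anomalous localisation}

When the components of $\Gamma^c$ are finite, $\sigma(H_\Gamma)$ is a
finite set. The scenario favoured in \cite[Section 1.2]{ES} is pure point
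spectrum, with a localisation length diverging at some points of this set.
It fails in the simplest three-dimensional example.

\begin{thm}\label{t2}
Let $\Gamma=\{x\in\Z^3: x_1+x_2+x_3\text{ is even}\}$ and $V_0=0$, so that
$\sigma(H_\Gamma)=\{6\}$. There is $c>0$ such that, for \emph{every} $g>0$,
almost surely the interval $|\lambda-6|\le c\min(g,1/g)$ lies in
$\sigma(H(g))$, and the spectrum there is purely absolutely continuous.
\end{thm}

The order $1/g$ is sharp, since \cite[Proposition 4.1]{ES} gives
localisation for $|\lambda-6|\ge C/g$.

\subsection{Earlier work and the method}

Kirsch and Krishna \cite{KK} found absolutely continuous spectrum in
certain trimmed models, using waves that vanish on $\Gamma$. No such waves
exist at the energies considered here, apart from $\lambda=6$ in
Theorem~\ref{t2}. Delocalisation at strong disorder near special energies
was seen numerically on Lieb lattices \cite{LDZR}.

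The closest work is the preprint \cite{OA1}, which obtains absolutely
continuous spectrum for the usual Anderson model with weak uniform
disorder, in a window near the band edge; see also \cite{BDH,Gao}. That
result does not apply here, because our effective disorder has no variance
and acts on only part of a multi-band operator. We use no theorem from
\cite{OA1}, but two ideas below appear there. One is to follow an
electrical network through successive revelations of the potential. The
other is to spread out the coupling of an exceptional region before
restoring its potential. Scattering matrices of absorbing ``ports'', their
closing by Cauchy variables, and the associated Dirichlet form appear in
\cite{OA2}. The underlying averaging identity is due to Lloyd \cite{Ll}.

We replace the potential by absorbers (ports) on sparser and sparser sets.
On average, restoring the potential at one port acts on the conductances
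$|S_{xy}|^2$ as a star--mesh transformation. Transience of $\Z^d$ keeps the
fluctuations small, so the surviving ports never decouple.
Section~\ref{s:pre} reduces both theorems to one weak-disorder problem.
Section~\ref{s:init} treats the first scale, including the strong
scatterers produced by the heavy tails. Sections~\ref{s:scr} and
\ref{s:ind} contain the induction, and Section~\ref{s:spec} the spectral
conclusion.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}

We identify the period lattice with $\Z^d$, measure distances between cells
in the maximum norm, and write $B(x,r)$ for cubes. Rounding is ignored.
Each argument has a large parameter $M$. We write $X\lesssim Y$ for
$X\le C(\log M)^CY$, and call a quantity \emph{negligible} if it is
$O(e^{-c\log^3M})$. An event holds \emph{with overwhelming probability}
(w.o.p.) if it fails with probability $O(M^{-K})$ for every $K$.

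We use the matrix Freedman inequality \cite{Tr}. If a martingale $X_j$ of
Hermitian $n\times n$ matrices starts at $0$, and its increments and its
predictable quadratic variation have norms at most $R$ and $v$, then
\begin{equation}\label{freed}
\PP\{\max_j\|X_j\|\ge t\}\le 2n\exp\big(-t^2/(2v+2Rt/3)\big).
\end{equation}
In particular, if $X_j\ge0$ are independent, $\|X_j\|\le R$ and $n\le M^C$,
then w.o.p.
\begin{equation}\label{chern}
\Big\|\sum X_j\Big\|\lesssim\Big\|\sum\E X_j\Big\|+R .
\end{equation}
The same holds for a union of boundedly many independent families.

\subsection{Strong-to-weak disorder coupling}\label{s:red}

We shall study, at energy zero and for small $\eta>0$, the operator
\begin{equation}\label{weak} h+\eta U+\eta V1_\Gamma . \end{equation}
Here $h$ is real, symmetric, periodic and of finite range on a periodic set
containing $\Gamma$, and $U$ is a real periodic potential. Condition {\bf
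Tail)} is invariant under real M\"obius maps. We may thus normalise $V$ so
that $\varrho(\infty)=1$ and its principal value mean is zero. This
multiplies $\eta$ by a constant, rescales $U$, and shifts $U$ on $\Gamma$.
We require:
\begin{enumerate}
\item[{\bf W1)}] $\Sigma=\{\det h(k)=0\}$ is an analytic hypersurface with
the properties in item 2 above. On $\Sigma$, the projection $\Pi$ onto
$\ker h(k)$ has constant rank, and $J=\Pi\,\partial_nh\,\Pi$ is invertible
on $\ker h(k)$. Here $n$ is a local unit normal.
\item[{\bf W2)}] $M_k(t)=(tJ+\Pi(U-i1_\Gamma)\Pi)^{-1}$ exists on
$\ker h(k)$ for all $t\in\R$, and $1_\Gamma M_k(\cdot)v\not\equiv0$ for
$0\ne v\in\ker h(k)$.
\item[{\bf W3)}] On some open part of $\Sigma$, for one choice of $n$, each
entry of $M_k$ between sites of $\Gamma$ has a pole in $\Im t>0$.
\end{enumerate}
All constants below are locally uniform in $(h,U)$ within this class.

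For Theorem~\ref{t1} we use a variant of the hedgehog lattice of
\cite[Section 6]{ES}. Attach a new site to each site of $\Gamma$, let these
carry the disorder, and put
\[ h=\begin{pmatrix}H(0)-\lambda&P_\Gamma^*\\P_\Gamma&0\end{pmatrix}. \]
With the potential $-1/(gV)$ on the new sites, eliminating them gives
$H(g)-\lambda$. Thus $\eta\asymp1/g$. The kernel of $h(k)$ is spanned by
the unit vector $e$ proportional to $(\varphi_k,-b_k)$, and
$M_k(t)=ee^*/(tJ+(U|_\Gamma-i)\|1_\Gamma e\|^2)$. Regularity of $\lambda$
and analyticity give {\bf W1)}--{\bf W3)}.

For Theorem~\ref{t2} let $E=\lambda-6\ne0$ and $\eta=\sqrt{g|E|}$. Multiply
$H(g)-\lambda$ on both sides by $(\eta/g)^{1/2}$ on $\Gamma$ and by
$(g/\eta)^{1/2}$ on $\Gamma^c$. The result is \eqref{weak}, where $-h$ is
the adjacency operator, $U=-E/g$ on $\Gamma$, and
$U=-\operatorname{sgn}E$ on $\Gamma^c$. In the stated window $\eta$ is
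small. After normalisation, the even value $U_e$ is bounded and the odd
value $U_o$ is a non-zero constant.

The surface $\{\sum\cos k_j=0\}$ is smooth, and its curvature is not
identically zero. It is connected, since its part in $[0,\pi]^3$ is
connected and meets every face. Testing on the points
$(t,\pi\pm t,\pi/2)$ and their permutations shows that its only non-zero
translation symmetry is $(\pi,\pi,\pi)$, which is zero in the dual torus.
Finally,
\[ M_k(t)=\begin{pmatrix}U_e-i&tj\\tj&U_o\end{pmatrix}^{-1},\qquad j\ne0, \]
whose first row is $(U_o,-tj)/(U_o(U_e-i)-t^2j^2)$. This gives {\bf
W1)}--{\bf W3)}.

\subsection{Ports}

Let $G_*=(h+\eta U-i\eta1_\Gamma)^{-1}$. By Lemma~\ref{free} below,
$\|G_*\|\le C/\eta$, so $G_*$ decays at rate $c\eta$ by the Combes--Thomas
argument. The operator $S_*=1+2i\eta P_\Gamma G_*P_\Gamma^*$ is symmetric
and unitary.

Encode a potential $w$ on $\Gamma$ with $\Im w\le0$ by
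$\omega=(w+i\eta)/(w-i\eta)$, so that $|\omega|\le1$. The true potential
$\eta V$ gives independent phases $u_x$ with bounded density. A
\emph{state} is a finitely supported $\omega$. Put
$G[\omega]=(h+\eta U+w)^{-1}$ and $T[\omega]=S_*(1-\omega S_*)^{-1}$. Then
\begin{gather}
T[\omega']-T[\omega]=T[\omega](\omega'-\omega)T[\omega']
 =T[\omega'](\omega'-\omega)T[\omega],\label{res}\\
G=G_*+2i\eta\,G_*(\omega+\omega T\omega)G_*,\qquad
T_{xy}=\frac{(w_x-i\eta)G_{xy}(w_y-i\eta)}{2i\eta}\quad(x\ne y).\label{GT}
\end{gather}

A site with $N_x=-\Im w_x>0$ is an (open) \emph{port}. Since
$\Im G=G^*NG$, the matrix $S=1+2i\sqrt N G\sqrt N$ on the ports is
symmetric and unitary. For $x\neq y$ we have $|S_{xy}|\le|T_{xy}|$. Define
\[ c_{xy}=|S_{xy}|^2\ \ (x\ne y),\qquad c_{xx}=0,\qquad
m_x=\sum_yc_{xy}=1-|S_{xx}|^2 . \]
Change $w$ to $w'$ on a finite set $D$ of ports, and let
$\zeta=(w'-w)/(w'-\bar w)$. By the resolvent identity, the block of $S$
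outside $D$, and (up to phases) the block $S_{\cdot D}$, become
\begin{equation}\label{mob}
S+S_{\cdot D}\,\zeta(1-S_{DD}\zeta)^{-1}S_{D\cdot}\,,\qquad
S_{\cdot D}(1-\zeta S_{DD})^{-1}(1-|\zeta|^2)^{1/2}.
\end{equation}

To \emph{close} a port $z$ is to restore its true potential. For our ports
this potential will be conditionally Cauchy, with centre
$\operatorname{Re}w_z$ and width $N_z$. Then $\zeta_z$ is uniform on the
circle, and closing gives
\begin{equation}\label{close}
S'_{xy}=S_{xy}+\tau S_{xz}S_{zy},\qquad
\E\tau=0,\quad \E|\tau|^2=1/m_z,\quad|\tau|\le2/m_z,
\end{equation}
where $\tau=\zeta_z/(1-\zeta_zS_{zz})$. More generally, the entries outside
$D$ are bounded holomorphic functions of $\zeta$. They are therefore
martingales under closing. By Parseval's identity, their mean squares at
$(r_z\zeta_z)_{z\in D}$ increase with each $r_z\in[0,1]$.

\subsection{A Wegner estimate}

Call a state \emph{admissible} if
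$|\omega_x-u_x|^2\le(4/\eta)(1-|\omega_x|^2)$ for all $x$. All states used
below are admissible.

\begin{lemma}\label{weg}
For finite $\Lambda$ and $t\ge1$, with probability at least
$1-C|\Lambda|^3/t$, all admissible states supported in $\Lambda$ satisfy
$\|T[\omega]\|\le Ct^2/\eta$.
\end{lemma}

\begin{proof}
Fix all phases but $u_x,u_y$. The corresponding block of $T[u1_\Lambda]$ is
$s(1-us)^{-1}$ for a contraction $s$. Up to a constant in the probability,
we may take $u_x,u_y$ uniform, and multiply both by a uniform phase
$\zeta$. The matrix $(1-\zeta us)^{-1}$ has positive real part for
$|\zeta|<1$. Kolmogorov's weak-$L^1$ inequality gives
$\PP\{|T_{xy}|>t\}\le C/t$. Hence $\|T[u1_\Lambda]\|\le Ct$ with the stated
probability.

If $\|\psi\|=1$ and $\|(1-\omega S_*)\psi\|=\epsilon$, then
$\sum(1-|\omega|^2)|S_*\psi|^2\le2\epsilon$. By admissibility,
$\|(1-u1_\Lambda S_*)\psi\|\le\epsilon+\sqrt{8\epsilon/\eta}$. Thus
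$\epsilon\ge c\eta/t^2$.
\end{proof}

\section{The first scale}\label{s:init}

In this section $M=1/\eta$.

\subsection{The averaged resolvent}

Let $X$ be the Fourier multiplier $(\eta+\dist(k,\Sigma))^{-1/2}$. Then
$\|X\|^2\le1/\eta$ and $\|X\delta_x\|\lesssim1$.

\begin{lemma}\label{free} For small $\eta$ the following hold.
\begin{enumerate}
\item[(a)] $G_*=XOX$ with $\|O\|\le C$.
\item[(b)] $|G_*(x,y)|\lesssim(1+|x-y|)^{-\gamma}$ for some
$\gamma\in(0,1]$.
\item[(c)] There are linear maps $v\mapsto\phi$ and $v\mapsto v'$ such that
$v=h\phi+v'$ and $\Im\langle v',G_*v'\rangle\ge c\|v'\|^2$. Moreover
$|\phi|_j+|v'|_j\le C_j|v|_{j+d+2}$, where $|v|_j=\sup(1+|x|)^j|v(x)|$.
\item[(d)] There is a cube $\mathcal U\subset\R^d\setminus\{0\}$ such that,
for any two sites $\alpha,\alpha'\in\Gamma$ of the unit cell,
$|G_*(\alpha+x,\alpha')|^2\ge c\eta^{d-1}$ for all but a fraction
$10^{-d-3}$ of the lattice vectors $x\in\eta^{-1}\mathcal U$.
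\end{enumerate}
\end{lemma}

\begin{proof}
Near $\Sigma$ write $k=k'+tn(k')$ with $k'\in\Sigma$. In a smooth local
frame, $h(k)$ is the direct sum of $t$ times an invertible matrix and an
invertible matrix. Taking a Schur complement and using {\bf W2)}, we get
\begin{equation}\label{symb}
G_*(k)=\eta^{-1}M_{k'}(t/\eta)+O(1),\qquad
\|\partial_{k'}^i\partial_t^jG_*(k)\|\le C_{ij}(\eta+|t|)^{-1-j}.
\end{equation}
Away from $\Sigma$ the symbol is uniformly smooth. This proves (a).

Being analytic and nowhere flat, $\Sigma$ is of finite type, and so are the
nearby parallel surfaces, uniformly. The Fourier transform of a smooth
density on such a surface is $O(|x|^{-\gamma})$
\cite[Chapter VIII, \S3.2]{St}. Integration in $t$ gives (b).

For (c), let the Fourier transform of $v'$ be $\chi(t)\Pi(k')\hat v(k')$,
where $\chi$ is a fixed even cutoff. The first block component of
$\hat v-\hat v'$ vanishes on $\Sigma$, so $\hat\phi=h^{-1}(\hat v-\hat v')$
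is smooth, with the loss of one derivative. We have
$\Im\langle v',G_*v'\rangle=\eta\|1_\Gamma G_*v'\|^2$. By \eqref{symb},
{\bf W2)} and compactness, the region $|t|\le\eta$ contributes at least
$c\|\Pi\hat v\|^2_{L^2(\Sigma)}\ge c\|v'\|^2$.

For (d), take $\eta x$ near a vector whose direction is a regular value of
the Gauss map, attained on the open set in {\bf W3)}. Let $k_j(x)$ be the
finitely many points of $\Sigma$ with normal along $x$. Stationary phase in
$k'$ gives
\[ G_*(\alpha+x,\alpha')=\eta^{(d-1)/2}
\Big(\sum_ja_j(\eta x)e^{ik_j(x)\cdot x}+o(1)\Big), \]
where $a_j$ is a non-zero multiple of
$\int M_{k_j}(t)_{\alpha\alpha'}e^{it\|\eta x\|_2}dt$. (By \eqref{symb} and
one integration by parts in $t$, the region $|t|>K\eta$ contributes
$O(\eta^{(d-1)/2}/K)$.) By {\bf W3)}, some $a_j$ is non-zero at a generic
$\eta x$.

No difference $k_i-k_j$, $i\neq j$, is locally constant, since $\Sigma$ has
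no translation symmetry. At a generic point there is therefore $y\in\Z^d$
such that no ratio of two of the numbers $e^{ik_j\cdot y}$ is a root of
unity. By the Vandermonde determinant, the sum above cannot be small at all
terms of a progression of bounded step along $y$, whose length is the
number of summands. By Szemer\'edi's theorem \cite{Sz}, it is bounded below
at all but a fraction $10^{-d-4}$ of any $K$ consecutive points along $y$,
for $K$ large and fixed. This persists for $\eta x$ in a small cube
$\mathcal U$.
\end{proof}

\subsection{The initial ports}

Put $\eta_1=\eta^{1/4}$ and $q=\eta/\eta_1$. Planar Brownian motion from
$-i\eta$ hits $\R$ at $\eta v$, with $v$ standard Cauchy. Consider the
event that it first reaches the line $\Im w=-\eta_1$, and does so at a
point with $|w|\le\eta^{1/5}$. Up to negligible errors, this event has
probability $q$ and contains $\{|\eta v|>\eta^{1/5}\}$. Its conditional
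probability $\pi(v)$ is even and at most $\min(1,q^2(1+v^2))$. Thus
$(1-Cq)\pi\le\varrho$ by {\bf Tail)}.

We may therefore realise the potential by giving each site, independently,
one of three types:
\begin{itemize}
\item a \emph{candidate}, with probability $q(1+O(q))$. It carries a value
$w^0_x$ with $\Im w_x^0=-\eta_1$ and $|w^0_x|\le\eta^{1/5}$. Given this
value, $\eta V(x)$ is Cauchy with centre $\operatorname{Re}w^0_x$ and width
$\eta_1$;
\item \emph{quiet}, with $|\eta V(x)|\le\eta^{1/5}$. We put
$w_x^0=\eta V(x)$;
\item \emph{loud}, with probability $O(q^2)$. We put $w_x^0=0$.
\end{itemize}
By the normalisation of $V$,
\begin{equation}\label{mom}
\E w_x^0=-i\eta+O(\eta q),\qquad \E|w_x^0|^2\le C\eta^{6/5}.
\end{equation}

Fix a large integer $k_0$. Let $R=\eta^{-1/(100d)}$ and $F=10d/\gamma$.
Define $r_*$ and $a_0$ by $r_*^F=R^{1/2}$ and $r_*=a_0^{(2F)^{k_0}}$. Link
non-quiet sites that are at distance at most $R^{1/2}$. In each component
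with at most $k_0$ sites, start from singletons and merge two groups
$\mathcal C,\mathcal C'$ whenever
\[ \dist(\mathcal C,\mathcal C')\le\max(r_{\mathcal C},r_{\mathcal C'})^F,
\qquad r_{\mathcal C}=a_0+\operatorname{diam}\mathcal C . \]
All the resulting groups have $r_{\mathcal C}\le r_*$. Let $Y_0$ be the set
of candidates that end as singletons, and call the other groups
\emph{obstacles}. For $Y\subset Y_0$, let $\omega^Y$ encode $w^0$ on $Y$
and the true potential elsewhere.

Write $\Lambda_L(\xi)=B(\xi,L\log^2L)$, and $j\Lambda$ for the concentric
dilate of a cube $\Lambda$. Call $\xi$ \emph{$(Y,L,\delta,\mu)$-good} if
the following hold in the state $\omega^Y1_{2\Lambda_L(\xi)}$.
\begin{enumerate}
\item[{\bf G1)}] $Y$ meets $B(\xi,L/2)$.
\item[{\bf G2)}] $m_x\ge\mu$ and $c_{xy}\le\delta m_xm_y$ for
$x,y\in Y\cap\Lambda_L(\xi)$.
\item[{\bf G3)}] For all real $f$ and $x,y\in Y\cap B(\xi,2L)$,
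\[ (Pf(x)-Pf(y))^2\le\delta E_\xi(f),\qquad
E_\xi(f)=\sum_{v,v'\in Y\cap\Lambda_L(\xi)}
e^{-\|v-\xi\|_1/L}c_{vv'}(f_v-f_{v'})^2 . \]
Here $Pf(x)$ is the average of $f$ over $Y\cap B(\xi,3L)$ with weights
$c_{x\cdot}$.
\end{enumerate}

\begin{prop}\label{init}
For every $K$ there are $k_0$ and $\beta>0$ such that, for small $\eta$ and
$L=\eta^{-20}$, each of the following has probability at least $1-\eta^K$:
\begin{enumerate}
\item[(a)] $|T[\omega^{Y_0}1_\Lambda]_{xy}|\le\eta^{-C_K}e^{-\eta^3|x-y|}$
for all $x,y$, where $\Lambda$ is a given cube of radius at most
$\eta^{-21}$;
\item[(b)] a given $\xi$ is $(Y_0,L,L^{-\beta},2\eta)$-good.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G=G[\omega^{Y_0}1_\Lambda]$. Outside an event of probability
$\eta^{K+1}$, no cube of radius $10R$ near $\Lambda$ contains more than
$k_0$ non-quiet sites, and $\|G\|$ and $\max_\Lambda|V|$ are at most
$\eta^{-C_K}$ (Lemma~\ref{weg}). We work on the remaining event.

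\emph{Step 1: no obstacles.} Let $w$ equal $w^0$ in $\Lambda$ and $-i\eta$
outside. Put $N=-\Im w$ and $G_1=(h+\eta U+w)^{-1}$. By \eqref{freed} and
\eqref{mom}, the real and imaginary parts of $X(w+i\eta1_\Gamma)X$ have
norm at most $\epsilon=\eta^{1/11}$ w.o.p. By Lemma~\ref{free}(a),
\begin{equation}\label{born}
G_1=G_*+XO'X,\quad\|O'\|\le C\epsilon,\qquad
\|X(N-\eta1_\Gamma)X\|\le\epsilon .
\end{equation}

\emph{Step 2: the obstacles are sparse.} Surround each obstacle
$\mathcal C$ meeting $\Lambda$ by a cube $Z_{\mathcal C}$ of radius
$r_{\mathcal C}^2$. The union $Z$ of these cubes misses $Y_0$. Tile space
by cubes of side $R$. The part of $Z$ in a tile is determined within
distance $R$. It has at most $n_0=CR^{\gamma/10}$ sites, and is non-empty
with probability at most $p=\eta^{7/5}$.

Let $G^f$ be the part of $G_*$ joining tiles whose indices differ by at
least $3$. Then $\|G^f\|$ and $\|G^f\delta_x\|^2$ are $O(1/\eta)$. By
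\eqref{chern}, w.o.p.
\[ \|1_ZX\|^2\lesssim n_0,\qquad \|1_ZG^f\|^2\lesssim n_0/\eta,\qquad
\|1_ZG^f\delta_x\|^2\lesssim p/\eta+n_0R^{-2\gamma} \]
for all $x$ near $\Lambda$.

Colour the tiles independently in two colours, and let $W_i$ be the union
of the tiles which, together with all their neighbours, have colour $i$.
Then $G^f$ is a constant multiple of the average of $1_{W_1}G^f1_{W_2}$.
Given the colouring, $Z\cap W_1$ and $Z\cap W_2$ are independent. Applying
\eqref{chern} to the second of these sets gives
\[ \|1_ZG^f1_Z\|^2\lesssim pn_0/\eta+n_0(p/\eta+n_0R^{-2\gamma})
\le a_0^{-2}. \]
Only boundedly many groups lie within $10R$ of a given one. For these we
use Lemma~\ref{free}(b) and the merging rule. Altogether,
\begin{equation}\label{cross}
\Big\|\sum_{\mathcal C\ne\mathcal C'}1_{Z_{\mathcal C}}G_*
1_{Z_{\mathcal C'}}\Big\|\lesssim a_0^{-1},\qquad
\|1_ZG_*\delta_x\|^2\lesssim a_0^{-1}\quad(x\in Y_0\cap\Lambda).
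\end{equation}

\emph{Step 3: restoring the obstacles.} Let $f$ be a unit vector vanishing
on $Z$. Then $\psi=Gf=G_1(f+\sum v_{\mathcal C})$, where $v_{\mathcal C}$
is supported on $\mathcal C$ and has polynomially bounded norm. Apply
Lemma~\ref{free}(c), centred at $\mathcal C$:
\[ v=G_1^{-1}\phi+v'-(\eta U+w)\phi . \]
Repeat this with the last term in place of $v$. Each repetition gains a
factor $C\eta^{1/5}r_*^{d+2}$. After boundedly many repetitions, and up to
errors smaller than any prescribed power of $\eta$, which we omit,
\[ \psi=G_1(f+v')\ \text{ outside }Z,\qquad v'=\sum v'_{\mathcal C}. \]
Here $v'_{\mathcal C}$ is supported in $Z_{\mathcal C}$ and, by linearity,
satisfies the lower bound of Lemma~\ref{free}(c). By \eqref{cross},
$\Im\langle v',G_*v'\rangle\ge c\|v'\|^2$.

Let $N'=N1_{Z^c}$. Since the true potentials are real,
$\|\sqrt{N'}\psi\|^2\le\Im\langle f,\psi\rangle$. The last bound in
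\eqref{born} holds for $N'$ with $2\epsilon$. Hence
\[ \Im\langle f+v',G_*(f+v')\rangle\le\Im\langle f,G_*(f+v')\rangle
+C\epsilon(\|Xf\|^2+\|Xv'\|^2). \]
As $\|Xv'\|^2\lesssim n_0\|v'\|^2$, we conclude that
\begin{equation}\label{src}
\|v'\|^2+\Im\langle v',G_*v'\rangle\lesssim\|1_ZG_*f\|^2+\epsilon\|Xf\|^2 .
\end{equation}

In particular $\|1_{Z^c}G1_{Z^c}\|\lesssim\eta^{-2}$. Conjugate $G^{-1}$ by
$e^{\eta^3\varphi}$, where $\varphi$ is within $R$ of $|\cdot-y|$ and is
constant near each $Z_{\mathcal C}$. The perturbation has norm $O(R\eta^3)$
and acts only in $Z^c$. The Neumann series and \eqref{GT} give (a).

\emph{Step 4: goodness.} Take $\Lambda=2\Lambda_L(\xi)$ and $f=\delta_x$
with $x\in Y_0\cap\Lambda$. By \eqref{born}--\eqref{src},
\[ \max_{y}|(G-G_*)_{xy}|+\eta_1\sum_y|(G-G_*)_{xy}|^2\lesssim a_0^{-1},
\qquad y\in Y_0\cap\Lambda. \]
Thus $c_{xy}=4\eta_1^2|G_{xy}|^2\lesssim a_0^{-2}\eta_1^2$.

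Tile space by cubes $Q$ one tenth the size of $\eta^{-1}\mathcal U$. Choose
a translation $e_0$ of the tiling nearest to the centre of
$\eta^{-1}\mathcal U$. Let $e$ be $e_0$ or one of its neighbours. By
Chernoff's inequality, w.o.p. each tile contains $(1+o(1))n_1$ points of
$Y_0$, where $n_1\asymp q\eta^{-d}$. The same inequality,
Lemma~\ref{free}(d) and the last display show that each port of $Q$ has
$c_{xy}\ge c\eta_1/n_1$ for nine tenths of the ports of $Q+e$, and
conversely. So $m_x\ge c\eta_1$, and {\bf G1)} and {\bf G2)} hold with
$\delta=1/a_0$.

Any two ports in one of these tiles have $n_1/2$ common neighbours in the
other. Hence $\eta_1\sum(f-\bar f)^2$, summed over the ports of
$Q\cup(Q+e)$, is at most $C$ times the energy of $f$ there. Let $f_Q$ be
the tile averages. In $B(\xi,4L)$ we obtain
\[ \eta_1\sum_Q\sum_{x\in Y_0\cap Q}(f_x-f_Q)^2
+\eta^{1-d}\sum_{Q\sim Q'}(f_Q-f_{Q'})^2\le CE_\xi(f). \]
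Effective resistances in a lattice cube are bounded for $d\ge3$. Therefore
$(Pf(x)-Pf(y))^2\lesssim(a_0^{-2}+\eta)E_\xi(f)$, which gives {\bf G3)}.
\end{proof}

\section{Screening}\label{s:scr}

A random set $Y\subset Y_0$ is \emph{$\rho$-screening} if, for each $x$ and
each $s\in[\rho,\rho^2]$, the following holds with probability at least
$1-e^{-\rho^{1/10}}$. Every admissible $\omega$ supported in $B(x,2s)$ and
equal to $\omega^Y$ on $B(x,2s)\setminus B(x,s)$ satisfies
\[ \|1_{B(x,s)}T[\omega]1_{B(x,2s)^c}\|\le e^{-\rho^{1/10}} . \]
We use this together with \eqref{res} and Lemma~\ref{weg}, with
$t=e^{\log^3\rho}$. Except with negligible probability, rows indexed by
$B(x,s)$ then change negligibly under any admissible modification in a
region of polynomial size outside $B(x,2s)$.

Call $x$ \emph{$r$-regular} if
\[ \sum_{y\notin B(x,r)}|T[\omega^Y1_{B(x,r)}]_{xy}|\,e^{|x-y|/r}\le1/2 . \]

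\begin{lemma}\label{scrA}
Let $r\ge\eta^{-4}$. Suppose that $\omega^Y_x$ is determined by the
independent site variables in $B(x,r)$, and that each site is $r$-regular
with probability at least $1-r^{-10d}$. Then $Y$ is $r^4$-screening.
\end{lemma}

\begin{proof}
The annulus contains $r$ well separated concentric annuli of width $10r^2$.
Independently, each consists of regular sites with probability at least
$1/2$. Thus we may assume that one of them, $\mathcal O$, does. By
Lemma~\ref{weg} we may also assume that $\|T\|\le e^{r/4}$ for all the
states involved.

Let $\psi=T[\omega]v$, where $v$ is a unit vector supported outside
$B(x,2s)$. By \eqref{res} and regularity, the value of
$(|\psi|+|v|)e^{\dist(\cdot,\mathcal O^c)/r}$ at any point of $\mathcal O$
is at most half its supremum. So $|\psi|\le e^{-r}$ on the middle layer of
$\mathcal O$ of width $2r^2$.

Let $Q$ be the cube enclosed by this layer. On $Q$ we have
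$\psi=T[\omega1_Q](v+1_{Q^c}\omega\psi)$. The sources in the layer are at
most $e^{-r}$. The others are at distance at least $r^2$ from $Q$, and are
suppressed by the decay of $S_*$. Hence $\|1_Q\psi\|\le e^{-r/2}$.
\end{proof}

By Proposition~\ref{init}(a), $Y_0$ is $\eta^{-16}$-screening.

Call $Y$ \emph{fresh} for a $\sigma$-algebra $\cF$ if $Y$ and $\omega^Y$
are $\cF$-measurable and, given $\cF$, the closing phases $\zeta_x$,
$x\in Y$, are independent and uniform. The set $Y_0$ is fresh.

The \emph{$a$-thinning} of a set is defined as follows. Sample its points
independently with probability $p=a^{-d-1}$, and keep those sampled points
that have no other sampled point within distance $a$. A thinning of an
$\cF$-measurable subset of a fresh set is fresh, once the sampling and the
newly restored potentials are added to $\cF$.

\begin{lemma}\label{scrB}
Let $Y$ be fresh and $\rho$-screening, where
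$\eta^{-16}\le\rho\le a\le\rho^C$, and put $r=a^{d+5}$. Let $Y^-\subset Y$
be $\cF$-measurable, with $\PP\{x\in Y\setminus Y^-\}\le r^{-12d}$ for all
$x$. Then each site is $r$-regular for the $a$-thinning of $Y^-$ with
probability at least $1-r^{-10d}$.
\end{lemma}

\begin{proof}
We may assume that $Y^-=Y$ in $B(x,2r)$. Start from $\omega^Y1_{B(x,r)}$,
with the value at $x$ reset to $0$.

Define $Z_0\subset Z_1\subset\cdots$ as follows. To form $Z_0$ start from
$\{x\}$, and to form $Z_{i+1}$ start from the $2\rho$-neighbourhood of
$Z_i$. Reveal the sampling in this set, add the $a$-neighbourhood of every
sampled point found, and repeat until nothing is added. Since
$pa^d\le1/a$, chains of $a$ sampled points have negligible probability. So
each step increases the radius by at most $3a^2$.

At step $i$, close the ports of $Z_i\setminus\{x\}$ that are not kept. Let
$\mu_i=\sum_{y\notin Z_i}c_{xy}$. By \eqref{res} and screening, all but a
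negligible part of $\mu_i$ lies within $2\rho$ of $Z_i$. A port there has
no revealed sampled point within distance $a$, so it is kept with
conditional probability at least $p/2$. Entries of $S$ at kept ports are
martingales, and rows have norm one. Hence
\[ \E\mu_{i+1}\le(1-p/2)\,\E\mu_i+\text{negligible}. \]

After $a^{d+2}$ steps, $\E\mu_i$ is negligible and $Z_i\subset B(x,r/2)$.
Closing the remaining ports that are not kept can only decrease this
expectation. So row $x$ of $T$ is negligible outside $B(x,r)$. Restoring
$\omega_x$ multiplies the row by at most $1+\|T\|$, which Lemma~\ref{weg}
controls. Beyond distance $2r$ we use the decay of $S_*$.
\end{proof}

\section{The induction}\label{s:ind}

Let $A=100d$. Take $\beta\le A^{-4}$ from Proposition~\ref{init} with
$K=20A^5$, and put
\[ L_0=\eta^{-20},\qquad L_{n+1}=L_n^{A^4},\qquad \delta_n=L_n^{-\beta}. \]
A centre $\xi\in L_n\Z^d$ is \emph{good} at level $n$ if it is
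$(Y_n,L_n,\delta_n,\eta(1+2^{-n}))$-good, and \emph{bad} otherwise. Write
\[ L=L_n,\quad M=L_{n+1},\quad\delta=\delta_n,\quad a'=L^A,\quad
a=L^{A^2},\quad\theta=L/a' . \]
Remove from $Y_n$ the points within $L^2$ of a bad centre, and let $Y'$ be
the $a'$-thinning of the rest. Remove from $Y'$ the points within $a$ of a
bad centre, and let $Y_{n+1}$ be the $a$-thinning of the rest. Each $Y_n$
is fresh for the resulting $\sigma$-algebra $\cF_n$. Goodness of $\xi$ at
level $n$ depends only on the variables in $3\Lambda_L(\xi)$.

\begin{prop}\label{ind}
For small $\eta$ and every $n$, each centre is bad at level $n$ with
probability at most $L_n^{-A^5}$. Moreover, $Y_n$ is $\rho_n$-screening for
some $\rho_n\in[L_n^c,L_n^{4/5}]$.
\end{prop}

The case $n=0$ has been proved. Assume the statement for $n$. By
Lemmas~\ref{scrA} and \ref{scrB}, $Y'$ and $Y_{n+1}$ are screening with
$\rho'=(a')^{4d+20}$ and $\rho=\rho_{n+1}=a^{4d+20}$, respectively. Note
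that $(\rho')^2\le a$ and $\rho^{d+2}\le M$. It remains to bound the
probability that a centre, say $0$, is bad at level $n+1$.

Put $\Lambda=\Lambda_M(0)$. By independence, outside an event of
probability $M^{-2A^5}$ the bad level $n$ centres in $3\Lambda$ can be
covered by $4A^4$ cubes of radius $7L\log^2L$. On this event, {\bf G1)} and
Chernoff's inequality give $|Y_{n+1}\cap B(0,M/2)|\ge M$ w.o.p. We assume
both properties and show that $0$ is then good w.o.p.

\subsection{The initial network}

Start from the state $\omega^{Y_n}1_{4\Lambda}$. Let $D$ be the set of
ports in $2\Lambda$ within $L^2$ of a bad centre. Then $|D|\le b:=L^{3d}$.
The other ports in $2\Lambda$ form the \emph{active} set $\cA$. Denote
their initial weights by $\bar m_x$. By {\bf G2)} and screening,
$\bar m_x\ge\eta\geq 1/L$ and $c_{xy}\le2\delta\bar m_x\bar m_y$ on $\cA$.

Functions $f$ will vanish outside $\cA$. Let $\varpi_x=e^{-\|x\|_1/M}$ and
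$\tilde f=\sqrt\varpi f$. Give an edge $\{x,y\}$ the weight
$\varpi_{xy}=\sqrt{\varpi_x\varpi_y}$ if both ends are active, and
$\varpi_{xy}=\varpi_x$ if only $x$ is. Let $\ell(f)$ be the mean of $f$
over $Y_{n+1}\cap B(0,M/2)$. Define
\[ \cE(f)=\sum_{\{x,y\}}\varpi_{xy}c_{xy}(f_x-f_y)^2+\theta^{-1}\ell(f)^2, \]
and let $\cE_0$ be this form in the initial state.

\begin{lemma}\label{ref}
Let $(\mathcal X,\kappa)$ be $(\cA,\delta)$ or $(\cA\cap Y',\theta)$. For
$\nu\ge0$ on $\mathcal X$, and for $K\subset\mathcal X$ with
$\bar m(K)\le\kappa^{-3/4}$,
\begin{align}
\sum\nu_x\tilde f_x^2&\lesssim
\Big(\max\frac{\nu_x}{\bar m_x}+\kappa\sum\nu_x\Big)\cE_0(f),\label{R1}\\
\sum_{x\in K}\bar m_x\tilde f_x^2&\le(1+\delta^{1/9})\,\cE_0(f).\label{R2}
\end{align}
\end{lemma}

\begin{proof}
Let $\cE_0(f)=1$. By screening, we may use {\bf G3)} with the present
conductances and with $Pf(x)=\sum_yc_{xy}f_y/\bar m_x$, and we may ignore
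edges longer than $2\rho_n$. The errors are negligible multiples of
$\|f\|_\infty^2$. They are absorbed at the end, because \eqref{R1} gives
$\|f\|^2_\infty\le e^{C\log^2M}$.

For each good $\xi$, let $\Phi(\xi)$ be the value of $Pf$ at a port of
$B(\xi,L/2)$. Far from $2\Lambda$ put $\Phi=0$. Merge the covering cubes
into well separated ones, and in each of these let $\Phi$ equal one of its
boundary values. Summing {\bf G3)} gives
$\sum\varpi|\nabla\Phi|^2\lesssim\delta$ on $L\Z^d$.

The weight $\varpi$ is a product of two-sided geometric weights, so it
satisfies the Poincar\'e inequality with constant $C(M/L)^2$. If $\bar\Phi$
is the weighted mean, then $\Psi=\sqrt\varpi(\Phi-\bar\Phi)$ therefore has
$\sum|\nabla\Psi|^2\lesssim\delta$.

The Green function of $\Z^d$ is at most $C/(1+|x|)$. Thus
$\Psi^2\lesssim\delta$. Also, for charges $\mu$ on an $a'/2$-separated set,
\[ \langle\mu,\Psi\rangle^2\lesssim
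\delta(\|\mu\|_2^2+\theta\|\mu\|_1^2). \]
Dualise, and use {\bf G3)} once more to pass from centres to ports. On
$\mathcal X$ we get
\begin{equation}\label{dec}
\sqrt\varpi(Pf-\bar\Phi)=h'+h'',\qquad
\|h'\|_2^2\lesssim\delta,\quad\|h''\|_\infty^2\lesssim\kappa .
\end{equation}
By Jensen's inequality, $\sum\varpi\bar m(f-Pf)^2\le C$. Averaging these
two bounds over the at least $M$ ports that define $\ell$ gives
$(\ell(f)-\bar\Phi)^2\lesssim\theta$. Since $\ell(f)^2\le\theta$, we may
drop $\bar\Phi$ from \eqref{dec}. This proves \eqref{R1}.

Let $\|\cdot\|_K$ be the norm of $\ell^2(K,\bar m)$. The edge part of
$\cE_0(f,f1_K)$ equals
\[ \|\tilde f\|_K^2-\langle\tilde f,\sqrt\varpi Pf\rangle_K
+O(\rho/M)\|\tilde f\|_K . \]
Since $c_{xy}\le2\kappa\bar m_x\bar m_y$ on $\mathcal X$, the edge part of
$\cE_0(f1_K)$ is at most
$(1+C\rho/M+2\kappa\bar m(K))\|\tilde f\|_K^2$. By \eqref{dec},
$\|\sqrt\varpi Pf\|_K^2\lesssim\delta+\kappa\bar m(K)\le2\delta^{1/4}$. The
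Cauchy--Schwarz inequality now gives \eqref{R2}.
\end{proof}

\subsection{The order of closing}

Let $J=\lceil\log^3M\rceil$ and $\mathcal C=D\cup(Y_{n+1}\cap2\Lambda)$. We
close $\cA\setminus Y_{n+1}$ in batches, each in uniformly random order.
\begin{itemize}
\item Batch $0$ is $\cA\setminus Y'$.
\item Batch $j$, for $1\le j\le2J$, consists of the remaining ports within
$5j\rho'$ of $\mathcal C$.
\item The last batch consists of all the rest.
\end{itemize}
After each of the batches $J,\dots,2J-1$ we \emph{move} $D$ towards its
true potential: we apply \eqref{mob} with $\zeta$ equal to one half of the
current closing phases. This preserves admissibility. Put
$\nu_x=\sum_{z\in D}c_{xz}$, so that $\sum\nu_x\le b$. Under a move,
\begin{equation}\label{move}
|S'_{xy}-S_{xy}|^2\le\nu_x\nu_y,\qquad\nu'_x\le3\nu_x\qquad(x,y\notin D).
\end{equation}
In terms of the original closing phases $\zeta$, after $j$ moves the ports
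of $D$ are at $r\zeta$, where $r=(3^j-1)/(3^j+1)$.

Consider the following range conditions on open active ports.
\begin{enumerate}
\item[{\bf B1)}] At all times, $c_{xy}$ is negligible if $|x-y|>2\rho$. At
the start of batch $j$, $1\le j\le 2J$, $c_{xy}$ is negligible if
$x\in\mathcal C$ (possibly $x\in D$) and $y$ is not in that batch.
\end{enumerate}
They hold w.o.p. Indeed, by Parseval's identity it suffices to bound
$\E c_{xy}$ after closing more ports. For the first claim, close all of
$(Y_n\cap4\Lambda)\setminus(Y_{n+1}\cup\{x,y\})$ and use the screening of
$Y_{n+1}$. For the second, close $Y_n\setminus Y'$ in
$4\Lambda\setminus2\Lambda$ and use the screening of $Y'$ around $y$. Take
$s=\rho'$ if $y\notin Y_{n+1}$, and $s=20J\rho'$ otherwise.

Let $\cE_t$ be the form after $t$ operations. If the next operation closes
$z$, put $\Delta_t=\cE_{t+1}-\min_{f_z}\cE_t$. If it is a move, put
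$\Delta_t=\cE_{t+1}-\cE_t$. Regard these as forms on $\R^{\cA}$, and let
$\hat\cE_t=\cE_0+\sum_{s<t}\Delta_s$. By induction, $\cE_t$ is the minimum
of $\hat\cE_t$ over the values at the closed ports.

We stop the process as soon as {\bf B1)} or one of the following fails.
\begin{enumerate}
\item[{\bf B2)}] $|\hat\cE_t-\cE_0|\le\delta^{1/5}\cE_0$.
\item[{\bf B3)}] $c_{xy}\le\delta^{1/2}\bar m_x\bar m_y$ for open active
$x,y$.
\item[{\bf B4)}] At the end of batch $J$ and of each later batch,
$\nu_y\le\theta^{1/2}\bar m_y$ and
$c_{xy}\le\theta^{3/5}\bar m_x\bar m_y$, for open active $y$ and
$x\in Y_{n+1}\cap\cA$.
\end{enumerate}

Let $\kappa=\delta$ during batch $0$, and $\kappa=\theta$ afterwards. Before
stopping,
\[ \cE_t(f)=\sum(1+O(\rho/M))m_x\tilde f_x^2
-\sum c_{xy}\tilde f_x\tilde f_y+\theta^{-1}\ell(f)^2, \]
and $\ell(f)^2\le C(\eta M)^{-1}\sum\bar m\tilde f^2$. Apply {\bf B2)} and
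\eqref{R2}, first to point masses and then to general $f$. We obtain
$m_x/\bar m_x=1+O(\delta^{1/9})$, and
\begin{equation}\label{sse}
\sum_{x,y\in K}c_{xy}\psi_x\psi_y\le\delta^{1/10}\sum_{x\in K}
\bar m_x\psi_x^2
\end{equation}
for any real $\psi$ and any set $K$ of open active ports with
$\bar m(K)\le\kappa^{-3/4}$.

\subsection{The process does not stop}

\begin{lemma} W.o.p. the process is not stopped by {\bf B2)}.\end{lemma}

\begin{proof}
Consider closing $z$. Put
\[ N_z(f)=\varpi_z\min_{\alpha\in\R}\sum_xc_{xz}(f_x-\alpha)^2
=\frac{\varpi_z}{m_z}\sum_{\{x,y\}}c_{xz}c_{yz}(f_x-f_y)^2 . \]
Let $E_z$ be the part of $\cE_t$ coming from edges whose active ends lie
within $2\rho$ of $z$. These edges have weight $\varpi_z(1+O(\rho/M))$. The
other edges contribute a negligible multiple of $\cE_0$ to $\Delta_t$,
which we omit. By \eqref{close},
\begin{gather*}
\Delta_t=(|\tau|^2m_z-1)N_z+O(\rho/M)(1+|\tau|^2m_z)N_z
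+2\operatorname{Re}(\tau W_z),\\
W_z=\sum_{\{x,y\}\not\ni z}\varpi_{xy}\bar S_{xy}S_{xz}S_{yz}(f_x-f_y)^2 .
\end{gather*}

First replace $\varpi_{xy}$ by $\varpi_z$ in $W_z$. Expand the square about
the minimising $\alpha$, and use $\|S\|=1$ and
$\sum_{y\ne z}\bar S_{xy}S_{yz}=-\bar S_{xz}S_{zz}$. This bounds the sum by
$2N_z$. The replacement costs at most $C(\rho/M)\sqrt{m_zN_zE_z}$. With
$B_z=N_z+(\rho/M)^2m_zE_z$, we therefore have
\[ |\Delta_t|\le C(1+|\tau|)B_z,\qquad
|\E_\tau\Delta_t|\le C(\rho/M)B_z . \]

By {\bf B3)} and \eqref{R1}, $B_z\lesssim\delta^{1/2}m_z\cE_0$. Since
$\rho^{d+2}\le M$, also $\sum_zB_z\le C\cE_0$. View the forms as matrices
in a basis orthonormal for $\cE_0$. The relation $-B\le\Delta\le B$ implies
$\Delta^2\le\|B\|B$. Hence
\[ \|\Delta_t\|\lesssim\delta^{1/2},\qquad
\E_\tau\Delta_t^2\lesssim\delta^{1/2}B_z . \]
If $i$ ports remain in the batch, $z$ is uniform among them, so the average
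of $B_z$ is at most $C/i$. The sum of $1/i$ over the whole process is
$\lesssim1$. So the predictable variation is $\lesssim\delta^{1/2}$, and
the drift is $\lesssim\rho/M$.

For a move, \eqref{move}, {\bf B1)}, {\bf B4)} and \eqref{R1} give
\[ \big(\sqrt{\cE_{t+1}}-\sqrt{\cE_t}\big)^2\le Cb\sum\nu_x\tilde f_x^2
\lesssim b(\theta^{1/2}+b\theta)\cE_0\le\theta^{1/3}\cE_0 . \]
All the moves together thus contribute $\lesssim\theta^{1/6}$. Now apply
\eqref{freed} with deviation $\delta^{1/5}/2$.
\end{proof}

\begin{lemma} W.o.p. the process is not stopped by {\bf B3)} or {\bf B4)}.
\end{lemma}

\begin{proof}
Fix a large integer $k$. As a source take either an active port $x$, for as
long as it is open, or the set $D$. For open active $y$ put
$\varphi_y=c_{xy}/(\bar m_x\bar m_y)$ or $\varphi_y=\nu_y/(b\bar m_y)$,
respectively. Then $\sum\bar m\varphi\le2$. Let
$\Phi=\sum\bar m_y\varphi_y^k$.

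Each $\varphi_y$ is the squared norm of a vector of rescaled entries of
$S$. By \eqref{close} and {\bf B3)}, closing $z$ adds to this vector a
centred increment. Its mean square is at most
$2c_{yz}\varphi_z/\bar m_y$, and its square is at most
$C\delta^{1/2}\varphi_z$. By Taylor's formula, the expected increase of any
part of the sum $\Phi$ is at most
\begin{equation}\label{incr}
C_k\sum_yc_{yz}\big(\varphi_y^{k-1}\varphi_z+\delta^{1/2}\varphi_z^k\big).
\end{equation}

Let $\chi=\delta^{1/(20k)}$ and $K=\{\varphi>2\kappa^{3/4}\}$. Then
\eqref{sse} applies to $K$. We bound $\varphi_y^{k-1}\varphi_z$ as follows:
\begin{itemize}
\item by $\chi(\varphi_y^k+\varphi_z^k)$, if
$\varphi_y/\varphi_z\notin[\chi,1/\chi]$;
\item otherwise by $\chi^{-k}(\varphi_y\varphi_z)^{k/2}$, if $y,z\in K$;
\item by $(2\kappa^{3/4}/\chi)^{k-1}\varphi_z$ in the remaining case.
\end{itemize}
So the sum of \eqref{incr} over $z$ is at most
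$C_k(\chi\Phi+\kappa^{2(k-1)/3})$. When $i$ ports remain in the batch, the
expected increase is at most this quantity divided by $i$.

Now consider a move. For the source $D$ it multiplies $\Phi$ by at most
$3^k$. For a source $x$ it changes each $\sqrt{\varphi_y}$ by at most
$\theta^{1/2}$, by \eqref{move} and {\bf B4)}. For large $k$ the new value
of $\Phi$ is then at most $(1+1/J)\Phi+\theta^{2(k-1)/3}$.

For a source $x$, initially $\Phi\le2(2\delta)^{k-1}$. So the stopped
process has $\E\Phi\lesssim\delta^{2(k-1)/3}$. A violation of {\bf B3)}
requires $\Phi\ge\delta^{k/2}/L$. As $k$ is arbitrary, Markov's inequality
and a union bound exclude this w.o.p.

Finally, let the source be $D$ or a point of $Y_{n+1}\cap\cA$. Let $e_j$ be
the expectation of $\Phi$ at the end of batch $j$, on the event that the
process has not stopped earlier. By {\bf B1)}, the ports outside a batch
contribute negligibly to $\Phi$ at its start. The ports inside it are gone
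at its end. So only the increments \eqref{incr} survive, and
\[ e_{j+1}\lesssim\chi e_j+\theta^{2(k-1)/3}\qquad(0\le j<2J). \]
Since $e_0\le(2L)^k$, we get $e_j\lesssim\theta^{2(k-1)/3}$ for
$J\le j\le 2J$. This bound persists through the last batch. Thus w.o.p.
$\varphi\le\theta^{3/5}$ at these times. Since
$b\theta^{3/5}\le\theta^{1/2}$, this is {\bf B4)}.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{ind}]
At the end of the process, $D$ is at $r\zeta$ with $1-r\le2\cdot3^{-J}$. By
\eqref{mob}, an entry of $S$ outside $D$, evaluated at $z\zeta$, is a
rational function $\sum a_jz^j$ of degree at most $b$, bounded by $1$ in
the disc. The area formula gives $\sum j|a_j|^2\le b$. So closing $D$
changes the entry by at most $b(1-r)$ in mean square, which is negligible.
By screening, resetting the state to $0$ outside $2\Lambda$ also has
negligible effect in $\Lambda$.

We have reached the state $\omega^{Y_{n+1}}1_{2\Lambda}$. Condition {\bf
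G1)} holds. Condition {\bf G2)} follows from {\bf B4)} and
$m_x/\bar m_x=1+O(\delta^{1/9})$, because $\delta_{n+1}\ge1/L$.

For {\bf G3)}, take $f$ on $Y_{n+1}\cap\Lambda$. Truncating it and
subtracting a constant, we may assume that $\ell(f)=0$ and that
$\|f\|_\infty$ is attained in $B(0,3M)$. Extend $f$ by zero. By {\bf B2)},
\eqref{R1} holds with the final form $\cE$ in place of $\cE_0$. In
particular $\|f\|_\infty^2\lesssim L\,\cE(f)$.

Edges leaving $\Lambda$, other than those to $D$, have either negligible
conductance or weight below $e^{-\frac12\log^2M}$. Edges to $D$ contribute
$\sum\nu\tilde f^2\le\theta^{1/3}\cE(f)$. Hence $\cE(f)\le CE_0(f)$, where
$E_0$ is the level $n+1$ energy in {\bf G3)}. Apply \eqref{R1} to the
measure $c_{x\cdot}/m_x$ and use {\bf B4)}. This gives
$(Pf(x))^2\lesssim\theta^{3/5}E_0(f)$, which implies {\bf G3)}.
\end{proof}

\section{Absolutely continuous spectrum}\label{s:spec}

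\begin{proof}[Proof of Theorems~\ref{t1} and \ref{t2}]
Let $I$ be the interval in question. By Section~\ref{s:red} and
compactness, Proposition~\ref{ind} applies to every $\lambda\in I$, except
$\lambda=6$ in Theorem~\ref{t2}.

The potential $w_x$ is a real M\"obius function of $gV(x)$. Let $v_*$ be
the value corresponding to $-i\eta$, and put
\[ S_z=1+2i|\Im v_*|\,P_\Gamma(H(0)+v_*1_\Gamma-z)^{-1}P_\Gamma^* . \]
After multiplication by a constant phase, which we suppress,
$S_\lambda=S_*$. For $\Im z>0$ we have $\|S_z\|<1$. Thus
$T_z[\omega]=S_z(1-\omega S_z)^{-1}$ is defined also for infinitely
supported $\omega$.

Fix $x\in\Gamma$. Let $u^x$ and $\omega^n$ be $u$ and $\omega^{Y_n}$ with
the value at $x$ reset to $0$. The function $\sigma_x(z)=T_z[u^x]_{xx}$ is
bounded by $1$ and does not depend on $V(x)$. Write $G_z=(H(g)-z)^{-1}$. By
the rank one formula, $|\sigma_x(\lambda+i0)|<1$ exactly when
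$G_{\lambda+i0}(x,x)$ is finite with positive imaginary part. For almost
every $\lambda$, all these boundary values exist almost surely. Fix such a
$\lambda$.

\emph{Step 1: $|\sigma_x(\lambda+i0)|<1$ with positive probability.}
Condition on $x$ being sampled in all the thinnings that lead to $Y_n$.
This does not change the law of $V$. It multiplies the probabilities of
level $j$ events by at most $L_j$.

We have $x\in Y_0$ with probability at least $q/2$. The probability that
$x$ is removed at step $j$ is at most $C/L_j$. So with probability at least
$q/4$, $x\in Y_n$ and the nearest level $n$ centre is good. Let $\Lambda_n$
be the doubled box of that centre. On this event $m_x\ge\eta$. Since
$1-|\omega^{Y_n}_x|^2\ge\eta$, resetting the value at $x$ gives
\begin{equation}\label{pos}
|T_\lambda[\omega^n1_{\Lambda_n}]_{xx}|^2\le1-\eta^2/4 .
\end{equation}

By freshness, $\E(\sigma_x(z)\mid\cF_n)=T_z[\omega^n]_{xx}$. This differs
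from $T_z[\omega^n1_{\Lambda_n}]_{xx}$ by
\[ \sum_{y\notin\Lambda_n}T_z[\omega^n1_{\Lambda_n}]_{xy}\;\omega^n_y\;
T_z[\omega^n]_{yx}. \]
Let $z\to\lambda$, and then $n\to\infty$. By screening and the decay of
$S_z$, the first factors are $o(1)(1+|x-y|)^{-3d}$ with probability
$1-o(1)$. For the last factors, subharmonicity and integration over $u_y$
give
\[ \E|T_z[\omega^n]_{yx}|^{1/2}\le\E|T_z[u^x]_{yx}|^{1/2}\le C . \]
So $\E(\sigma_x(\lambda+i0)\mid\cF_n)$ differs from the entry in
\eqref{pos} by $o(1)$ in probability.

On $\{x\in Y_n\}$, the $\sigma$-algebra $\cF_n$ determines $V$ in a
punctured neighbourhood of $x$ whose radius tends to infinity. Also,
$\sigma_x(\lambda+i0)$ is an $L^1$ limit of functions of finitely many
$V(y)$, $y\ne x$. On this event it is therefore within $o(1)$ of its
conditional expectation, in $L^1$. Hence $|\sigma_x(\lambda+i0)|<1$ with
probability at least $q/4$.

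\emph{Step 2: all sites.} By ergodicity, almost surely
$\Im G_{\lambda+i0}(y,y)>0$ for some $y\in\Gamma$. We pass to the other
sites as in \cite[Section 6.2]{Gao}. The function $G_z(x,y)$ is of bounded
type. It is not identically zero, because all shortest paths contribute
with the same sign at large $z$. So its boundary value is non-zero for
almost every $\lambda$.

Adding $t$ to the potential at $y$ turns $G(x,x)$ into
\[ G(x,x)-\frac{t\,G(x,y)^2}{1+tG(y,y)} . \]
For real $t$ this traces a circle in the closed upper half-plane, so it is
real for at most one $t$. Since $V(y)$ has a positive density, almost
surely $|\sigma_x(\lambda+i0)|<1$ for every $x\in\Gamma$.

\emph{Step 3: purity.} By Fubini's theorem, almost surely the spectral
measure of $\delta_x$ has positive density almost everywhere in $I$. Its
singular part in $I$ is carried by the null set on which
$|\sigma_x(\lambda+i0)|<1$ fails. This set does not depend on $V(x)$. The
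average of the spectral measure over $V(x)$ is absolutely continuous
\cite{SW}, so the singular part vanishes almost surely.

This proves the theorems on the invariant subspace generated by
$\ell^2(\Gamma)$. On its orthogonal complement, $H(g)-\lambda$ agrees with
the invertible operator $H(0)+v_*1_\Gamma-\lambda$. So the complement has
no spectrum in $I$, except possibly $\lambda=6$ in Theorem~\ref{t2}. That
point carries no mass, because the free Laplacian has no eigenvalues.
\end{proof}

\end{document}
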